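\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amssymb,mathtools}
\usepackage[margin=29mm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb F}
\newcommand{\Prob}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\one}{\mathbf 1}

\title[An almost quadratic gain over the Gilbert--Varshamov bound]{A probabilistic construction of binary codes exceeding the Gilbert--Varshamov bound by an almost quadratic factor}
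\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A(n,d)$ be the largest size of a binary code of length $n$ and minimum distance $d$. We prove that, when $d/n$ is bounded away from $0$ and $1/2$,
\[
A(n,d)\ge n^{2-o(1)}\,\frac{2^n}{\sum_{i<d}\binom ni}.
\]
The bound of Jiang and Vardy has a factor of order $n$ in place of $n^{2-o(1)}$. We let an abelian group $G$ of order $n^{1-o(1)}$ permute the coordinates, and we take a union of $G$-invariant cosets of the kernel of a random matrix over $\F_2G$. Counting low-weight words up to the action of $G$ gains a factor $|G|$. A small proportion of the coordinates lies in short orbits. These supply $2^m$ choices for each coset, with $m=n^{1-o(1)}$, and a greedy selection gains a further factor of order $m$. The algebra $\F_2G$ is a product of fields, and words vanishing in some factors are more likely to lie in the kernel. We control them by a stability theorem for the inequality between the dimension of an abelian code and its number of low-weight words.
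\end{abstract}

\maketitle

\section{Introduction}

Let $A(n,d)$ be the largest size of a subset of $\F_2^n$ with minimum Hamming distance at least $d$, and put $\Vol(n,r)=\sum_{i\le r}\binom ni$. The bound of Gilbert and Varshamov \cite{Gil,Var} is
\begin{equation}\label{eq:gv}
A(n,d)\ge\frac{2^n}{\Vol(n,d-1)}.
\end{equation}
We fix $0<\delta_0<1/4$ and consider the range
\[
\delta_0n\le d\le\left(\tfrac12-\delta_0\right)n.
\]
The problem is to determine how much larger than the right-hand side of~\eqref{eq:gv} a code can be in this range.

Jiang and Vardy \cite{JV} gained a factor of order $n$ for $d/n\le0.499$, using the local sparsity of the graph that joins words at distance less than $d$. Vu and Wu \cite{VW} extended this to the whole range and to other alphabets. For linear codes, Gaborit and Z\'emor \cite{GZ} obtained a factor of order $n$ at rate $1/2$ and special lengths, by counting the low-weight words of a random double circulant code up to cyclic shifts. A factor of order $\sqrt n$ at every rate follows from the work of Hao, Huang, Livshyts and Tikhomirov \cite{HHLT}, and Yuan and Zhu \cite{YZ} recently raised it to order $n$; see also \cite{Lin,Sub}. We know of no bound for $A(n,d)$ in the literature with a factor growing faster than $n$.

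For sphere packings, the corresponding linear factor has been passed. Klartag \cite{Kla} obtained a factor of order $n^2$ by deforming an ellipsoid. His method has since been combined with the cyclotomic symmetries of Venkatesh \cite{Ven} in \cite{AGZ,GGS}. It relies on continuous deformations, which are not available in $\F_2^n$.

We start instead from an idea of Giannoni and Neri \cite{GN}, who used it to construct maximum $h$-scattered subspaces. They take the kernel of a random matrix over an auxiliary algebra and count the forbidden vectors up to a group of units. When the algebra is a product of fields, they handle the vectors vanishing in some factors by an inequality between dimensions and supports, together with its equality case. We carry this plan over to the Hamming metric, with a group algebra as the auxiliary algebra. The result is the following.

\begin{theorem}\label{thm:main}
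Let $0<\delta_0<1/4$. For every sufficiently large $n$ and every integer $d$ with $\delta_0n\le d\le(1/2-\delta_0)n$,
\[
A(n,d)\ge n^2\exp\bigl(-13\sqrt{\ln n\,\ln\ln n}\bigr)\,\frac{2^n}{\Vol(n,d-1)}.
\]
\end{theorem}

The codes are unions of cosets of a linear code, and are not claimed to be linear. Theorem~\ref{thm:main} concerns the size of a code. It does not decide whether the asymptotic rate given by~\eqref{eq:gv} is optimal.

The gain is a product of two factors. Suppose that a group $G$ permutes the coordinates and preserves a linear code $\cC$. The low-weight words in a $G$-invariant coset of $\cC$ come in orbits, which gains a factor $|G|$, as in \cite{GZ,GN}. If each coset can be chosen in $2^m$ ways, a greedy selection gains a factor of order $m$, as in \cite{JV}. Here $m$ is at most the number of orbits on the coordinates. For a free action this gives $|G|m\le n$, so we add many short orbits to the regular ones.

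The short orbits perturb the count of words vanishing in some factors of $\F_2G$, and the usual bound for this count leaves no room for a perturbation. We prove that it is close to an equality only for codes close to the space of functions on a quotient $G/K$ (Theorem~\ref{thm:stability}). We then take $G=(\mathbb Z/p^a\mathbb Z)^k$, with $a$ and $k$ both large. Every nontrivial subgroup meets the $p$-torsion subgroup, which has order only $n^{o(1)}$. A small change in the redundancy on the characters trivial on that subgroup therefore creates room for all $K\ne1$ at once. At the same time, $G$ has $n^{1-o(1)}$ cyclic quotients of order $n^{o(1)}$, which serve as the short orbits.

Section~\ref{sec:abelian} proves the stability theorem and three estimates for Hamming balls. Section~\ref{sec:random} describes the random construction. Section~\ref{sec:vanishing} bounds the words vanishing in some factors. Section~\ref{sec:cosets} selects the cosets and proves Theorem~\ref{thm:main}.

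\section{Low-weight words and abelian codes}\label{sec:abelian}

We write $\log$ for the logarithm to base $2$, $h$ for the binary entropy function, and $H$ and $I$ for Shannon entropy and mutual information. The letters $c$ and $C$ denote positive constants, which may change from line to line. All constants depend only on $\delta_0$, and all asymptotic estimates are uniform in $d$. Put
\[
\mathcal I=[\delta_0/2,\ 1/2-\delta_0/2].
\]
Let $\Prob_\delta$ be the law of a word whose coordinates are independent and equal to $1$ with probability $\delta<1/2$. A set $E\subseteq\F_2^n$ of words of weight at most $\delta n$ satisfies
\begin{equation}\label{eq:tilt}
|E|\le2^{nh(\delta)}\,\Prob_\delta(E).
\end{equation}
An \emph{information set} of a binary linear code $A$ is a set $J$ of coordinates such that the restriction $A\to\F_2^J$ is bijective.

Let $G$ be an abelian group of odd order, let $R=\F_2G$, and let $\widehat G$ be the group of characters of $G$ with values in $\overline{\F}_2^{\,*}$. We call the orbits of $\chi\mapsto\chi^2$ on $\widehat G$ \emph{blocks}. Then
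\[
R=\prod_eF_e,
\]
where $e$ runs over the blocks and $F_e$ is a field of degree $|e|$ over $\F_2$. A union $T$ of blocks is called \emph{closed}. It determines an ideal $R_T$ of dimension $|T|$. For an $R$-module $M$ we put $M_T=R_TM$, and we write $y_T$ for the component of $y\in M$ in $M_T$. The \emph{spectrum} of $y$ is the union of the blocks $e$ with $y_e\ne0$. The vectors fixed by a subgroup $K$ form the space $M^K=M_{K^\perp}$, where $K^\perp$ is the set of characters trivial on $K$.

The bound $2^{th(\delta)|T|}$ below is the known inequality for balanced codes \cite{Pir,Shp,BM,FL}. We need it for cosets, and in a form that can be sharpened.

\begin{lemma}\label{lem:balanced}
Let $T\ne\varnothing$ be closed and let $0<\delta<1/2$.
\begin{enumerate}
\item There is a random word $Y$ of $R_T$, whose law is $G$-invariant and whose coordinates have mean $\delta$, such that for all $t\ge1$ and $x\in R^t$,
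\[
\#\{y\in x+R_T^t:\wt(y)\le\delta t|G|\}\le2^{tH(Y)}\le2^{th(\delta)|T|}.
\]
\item If $y\in R$ has law $\Prob_\delta$, then each value of $y_T$ has probability at most
\[
2^{-|T|}\bigl(1+(1-2\delta)^{|G|/|T|}\bigr)^{|T|}.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
For $0<\zeta\le1$ put $\mathcal Z=\sum_{y\in R_T}\zeta^{\wt(y)}$, and give $y\in R_T$ the probability $\zeta^{\wt(y)}/\mathcal Z$. The mean weight tends to $0$ as $\zeta\to0$, and equals $|G|/2$ at $\zeta=1$. Choose $\zeta$ so that it is $\delta|G|$, and let $Y$ have this law. Then $2^{H(Y)}=\mathcal Z\zeta^{-\delta|G|}$. The function $\zeta^{\wt}$ has a nonnegative Fourier transform, so by Poisson summation its sum over any coset of $R_T$ is at most $\mathcal Z$. The count in (1) is thus at most $\zeta^{-\delta t|G|}\mathcal Z^t=2^{tH(Y)}$. Restriction to an information set gives $H(Y)\le h(\delta)|T|$.

For (2), put $\rho=1-2\delta$. Prescribing $y_T$ amounts to prescribing $\langle w,y\rangle$ for all $w$ in an ideal $A$ of dimension $|T|$. The probability is therefore at most $2^{-|T|}\sum_{w\in A}\rho^{\wt(w)}$. Let $J$ be an information set of $A$. The weight of $w$ is the average over $g\in G$ of $(|G|/|T|)\wt(w|_{gJ})$, and each $gJ$ is an information set. By convexity, the sum is at most $(1+\rho^{|G|/|T|})^{|T|}$.
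\end{proof}

\subsection{The case of near equality}

The next proof uses a biased version of the swap rounding of Chekuri, Vondr\'ak and Zenklusen \cite{CVZ}. It rests on the symmetric exchange property of bases \cite{Bru}: if $J_1,J_2$ are information sets and $x\in J_1\setminus J_2$, then there is $x'\in J_2\setminus J_1$ such that $J_1-x+x'$ and $J_2-x'+x$ are both information sets.

\begin{lemma}\label{lem:exchange}
Let $\delta\in\mathcal I$, and let $Y$ be a random word of a binary linear code $A$, with every coordinate of mean $\delta$. Put $s=h(\delta)\dim A-H(Y)$. Let $J,J'$ be information sets and $j=|J\setminus J'|$. Suppose that, in every bijection between $J\setminus J'$ and $J'\setminus J$, at least $j/2$ of the pairs $(x,x')$ satisfy $\Prob(Y_x\ne Y_{x'})\ge\delta/2$. Then $s\ge cj$.
\end{lemma}
\begin{proof}
We have $s\ge0$, and we may assume $j>0$. Put $\beta=\log((1-\delta)/\delta)$ and $\eta=\min\{1/2,\beta/8\}$. Define $\psi(0)=-\log(1-\delta)$ and $\psi(1)=-\log\delta=\psi(0)+\beta$. Then $\E\psi(Y_x)=h(\delta)$. If a set $J_0$ of coordinates is a function of a random variable $\omega$, the nonnegativity of relative entropy gives
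\begin{equation}\label{eq:cross}
H(Y_{J_0}\mid\omega)\le\E\sum_{x\in J_0}\psi(Y_x).
\end{equation}

Start with $J_1=J$ and $J_2=J'$, and perform $j$ steps. At step $i$, choose a symmetric exchange pair $(x_i,x_i')$ by a fixed rule depending only on $(J_1,J_2)$. With probability $1/2-\eta(Y_{x_i}-Y_{x_i'})$, keep $x_i$, that is, replace $x_i'$ by $x_i$ in $J_2$. Otherwise keep $x_i'$, replacing $x_i$ by $x_i'$ in $J_1$. Let $\omega$ be the sequence of decisions. It determines the pairs, which form a bijection between $J\setminus J'$ and $J'\setminus J$. It also determines the final information set $J^*=J_1=J_2$. Put
\[
\tau=(Y_{x_i}+Y_{x_i'})_{i\le j}\in\F_2^j,\qquad D=\E\wt(\tau).
\]

Given $Y$ and the earlier decisions, the kept coordinate at step $i$ has mean equal to the average of $Y_{x_i}$ and $Y_{x_i'}$, decreased by $\eta$ if they differ. Hence $\E\wt(Y_{J^*})=\delta\dim A-\eta D$, and \eqref{eq:cross} gives
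\[
H(Y\mid\omega)\le h(\delta)\dim A-\beta\eta D.
\]
A decision is a fair coin when the two coordinates agree. Since $1-h(1/2+\eta)\le4\eta^2$, it follows that $I(Y;\omega)\le4\eta^2D$. Adding the two estimates, we obtain
\begin{equation}\label{eq:small}
s\ge(\beta\eta-4\eta^2)D\ge4\eta^2D\ge I(Y;\omega).
\end{equation}

Let $r(\omega)$ be the rank of the linear map $y\mapsto(y_{x_i}+y_{x_i'})_{i\le j}$ on $A$. Its kernel has an information set $J_0\subseteq J$ with $|J\setminus J_0|=r(\omega)$. The word $Y$ is determined by $\omega$, $\tau$ and $Y_{J_0}$. Also $H(\tau)\le jh(D/j)$ and $\psi\ge\psi(0)$. By \eqref{eq:cross} and \eqref{eq:small},
\[
h(\delta)\dim A-2s\le H(Y\mid\omega)\le jh(D/j)+h(\delta)\dim A-\psi(0)\,\E r(\omega).
\]
Thus some value of $\omega$ has rank
\begin{equation}\label{eq:rank}
r\le C\bigl(s+jh(D/j)\bigr).
\end{equation}

Now fix the pairs belonging to this value. Let $\tau'$ be the vector of sums along these fixed pairs, for the unconditioned word $Y$. Then $H(\tau')\le r$. Put $P_x=\Prob(Y_x=1\mid\tau')$, and let $\KL$ denote binary relative entropy. We have
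\[
\sum_{x\in J}\E\KL(P_x\Vert\delta)=\sum_{x\in J}\bigl(h(\delta)-H(Y_x\mid\tau')\bigr)\le s+r,
\]
and the same holds for $J'$. When $\tau_i'=1$, we have $P_{x_i}+P_{x_i'}=1$, so one of these two numbers is at least $1/2$. The hypothesis therefore gives
\[
2(s+r)\ge\frac j2\cdot\frac\delta2\,\KL(1/2\Vert\delta).
\]
By \eqref{eq:small} and \eqref{eq:rank}, $r/j$ tends to zero with $s/j$, uniformly for $\delta\in\mathcal I$. Hence $s/j$ is bounded below.
\end{proof}

\begin{theorem}\label{thm:stability}
Let $p$ be an odd prime and let $G$ be an abelian $p$-group generated by $k\ge1$ elements. Let $T\ne\varnothing$ be closed and let $\delta\in\mathcal I$. There is a subgroup $K\le G$ such that, for all $t\ge1$ and $x\in R^t$,
\[
\#\{y\in x+R_T^t:\wt(y)\le\delta t|G|\}\le2^{t(h(\delta)|T|-s)},
\qquad
s\ge\frac ck\min\{|T|,\,|T\mathbin{\triangle}K^\perp|\}.
\]
\end{theorem}
\begin{proof}
Put $A=R_T$, take $Y$ from Lemma~\ref{lem:balanced}, and put $s=h(\delta)|T|-H(Y)$. The number $\kappa(g)=\Prob(Y_x\ne Y_{gx})$ does not depend on the coordinate $x$. Let $K$ be the subgroup generated by the elements $g$ with $\kappa(g)<\delta/2$.

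For such an element, $(1+g)Y$ lies in a code of dimension $\dim A-\dim A^{\langle g\rangle}$, and its coordinates have mean less than $\delta/2$. Moreover, $Y$ is determined by $(1+g)Y$ and its restriction to an information set of $A^{\langle g\rangle}$. Thus
\[
s\ge\bigl(h(\delta)-h(\delta/2)\bigr)\bigl(\dim A-\dim A^{\langle g\rangle}\bigr).
\]
Since $\dim_{\F_p}K/K^p\le k$, at most $k$ of these elements suffice to generate $K$. Consequently,
\[
i:=|T\setminus K^\perp|=\dim A-\dim A^K\le Cks.
\]

View $A^K$ as an invariant code on $G/K$, of dimension $|T\cap K^\perp|$ and length $|K^\perp|$. Averaging over the translates of an information set, we find two information sets whose difference has size
\[
j_0\ge\frac{|T\cap K^\perp|\,|K^\perp\setminus T|}{|K^\perp|}\ge\frac12\min\{|T\cap K^\perp|,\,|K^\perp\setminus T|\}.
\]
Lift both to $G$ by the same transversal of $K$. Extend the lifts to information sets $J,J'$ of $A$ by adding $i$ coordinates to each. Then $j=|J\setminus J'|\ge j_0-i$. In a bijection between $J\setminus J'$ and $J'\setminus J$, at most $2i$ pairs involve an added coordinate. Every other pair lies in two different cosets of $K$, and so satisfies $\Prob(Y_x\ne Y_{x'})\ge\delta/2$.

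If $j_0\ge5i$, then $j\ge4i$, and Lemma~\ref{lem:exchange} gives $j_0\le j+i\le Cs$. In either case $i+2j_0\le Cks$. Finally, $i+2j_0\ge\min\{|T|,|T\mathbin{\triangle}K^\perp|\}$.
\end{proof}

\subsection{Three estimates for Hamming balls}

\begin{lemma}\label{lem:ball}
There is a constant $C_1\ge1$ such that the following hold for large $n$, whenever $\delta\in\mathcal I$ and $\delta n$ is an integer.
\begin{enumerate}
\item Partition the $n$ coordinates into $b$ parts of size at least $\ln^2n$. At most $C_12^{-b}\Vol(n,\delta n)$ words of weight at most $\delta n$ have a prescribed parity on every part.
\item If $w\in\F_2^n$ has weight $i$ and $j\le\delta n$, then
\[
\Bigl|\sum_{\wt(y)=j}(-1)^{\langle w,y\rangle}\Bigr|\le2^{nh(\delta)-c\min\{i,n-i\}}.
\]
\item Let $\alpha_1,\ldots,\alpha_4\in\operatorname{GL}(n,2)$ and $w\in\F_2^n$. The equation $\sum_i\alpha_iy_i=w$ has at most $2^{(3h(\delta)-c)n}$ solutions in words of weight at most $\delta n$.
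\end{enumerate}
\end{lemma}
\begin{proof}
For (1), put $\gamma(\phi)=1-\delta+\delta\exp(\mathrm i\phi)$, so that $|\gamma(\phi)|\le\exp(-c\phi^2)$ on $[-\pi,\pi]$. Under $\Prob_\delta$, the expectation of $\exp(\mathrm i\phi\wt(y))$ on the event that the parities are the prescribed ones is
\[
\prod_O\frac{\gamma(\phi)^{|O|}\pm\gamma(\phi+\pi)^{|O|}}2,
\]
where $O$ runs over the parts. Its modulus has period $\pi$. For $|\phi|\le\pi/2$ we have $|\gamma(\phi+\pi)|\le\exp(-c\phi^2/2-c)$, so the modulus is at most
\[
2^{-b}\exp(-cn\phi^2/2)\bigl(1+\exp(-c\ln^2n)\bigr)^n.
\]
By Fourier inversion, the probability of the prescribed parities together with any given weight is at most $C2^{-b}/\sqrt n$. A word of weight $\delta n-i$ has probability $2^{-nh(\delta)}((1-\delta)/\delta)^i$. Summing over $i\ge0$ and using $\binom n{\delta n}\ge c2^{nh(\delta)}/\sqrt n$ proves (1).

The sum in (2) is the coefficient of $x^j$ in $(1+x)^{n-i}(1-x)^i$. Put $\zeta=\delta/(1-\delta)$. On the circle $|x|=\zeta$, this polynomial has modulus at most
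\[
(1+\zeta)^n\left(\frac{1+\zeta^2}{(1+\zeta)^2}\right)^{\min\{i,n-i\}}.
\]
Cauchy's estimate gives (2), because $\zeta^{-j}(1+\zeta)^n\le2^{nh(\delta)}$.

For (3), Fourier inversion and H\"older's inequality bound the number of solutions by the number of solutions of $y_1+y_2+y_3=y_4$. The sum of three independent words of law $\Prob_\delta$ has independent coordinates of mean $(1-(1-2\delta)^3)/2\ge\delta+c$. It has weight at most $\delta n$ with probability at most $2^{-cn}$. Now apply \eqref{eq:tilt} to $(y_1,y_2,y_3)$.
\end{proof}

\section{A random construction with an auxiliary group}\label{sec:random}

From now on $n$ is large, $\delta=d/n\in[\delta_0,1/2-\delta_0]$, and $B$ is the set of words of $V=\F_2^n$ of weight less than $d$. Note that $2^{nh(\delta)}/n\le|B|\le2^{nh(\delta)}$.

Choose a prime $p$ with $\ln^2n\le p\le2\ln^2n$. Put $k=\lfloor\sqrt{\log_pn}\rfloor$, and let $a$ be the largest integer with $p^{ak+a+3k+1}\le n$. Then $k\to\infty$, $k=o(p)$ and $k-5\le a\le k+2$. Let $G$ be the product of $k$ cyclic groups of order $p^a$, and set
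\[
Z=\{g:g^p=1\},\qquad N=\{g:g^{p^2}=1\},\qquad\mu=p^{-k},\qquad\ell=p^{a-1}.
\]
Thus $|Z|=\mu^{-1}$ and $|N|=\mu^{-2}$. Put
\[
X=\widehat G\setminus N^\perp,\qquad X_0=Z^\perp\setminus N^\perp.
\]
The set $X_0$ consists of the $(\mu-\mu^2)|G|$ characters of order $\ell$. The set $X\setminus X_0$ consists of the $(1-\mu)|G|$ characters of order $p^a$.

Define $t,n_1,m,f$ by
\[
t=\lfloor(1-\mu^3)n/|G|\rfloor,\qquad n_1=t|G|,\qquad n=n_1+m\ell+f,\qquad0\le f<\ell.
\]
The choice of $a$ gives $p^{a+3k+1}\le n/|G|<p^{a+4k+2}$. Hence
\begin{equation}\label{eq:sizes}
t\ge p^{a+3k},\qquad\tfrac12\mu^3n\le m\ell\le2\mu^3n,\qquad|G|=o(m),\qquad|G|m\ge n^2p^{-9k-6}.
\end{equation}

We let $G$ act on the coordinates with $t$ regular orbits, $m$ \emph{short} orbits of size $\ell$, and $f$ fixed points. Each short orbit has the form $G/\bigcap_{\chi\in\Gamma}\ker\chi$, where $\Gamma\le\widehat G$ is cyclic of order $\ell$. Its permutation module contains exactly the characters of $\Gamma$, once each. There are at least $|X_0|/\ell$ choices for $\Gamma$, and we use them as evenly as possible. Each is then used $O(\mu^2t)$ times. A character of $X$ lies in at most one such $\Gamma$. Therefore, for closed $T\subseteq X$,
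\begin{equation}\label{eq:dimVT}
V_T=R_T^t\oplus V_T^{\mathrm{short}},\qquad\dim V_T^{\mathrm{short}}=O(\mu^2t|T|).
\end{equation}
We write $y^\reg$ for the restriction of a word $y$ to the regular orbits.

The $N$-orbits have size $\mu^{-2}$ inside the regular orbits, and size $p$ inside the short ones. Apart from the fixed points, their number is
\[
b=\mu^2n_1+m\ell/p=O(\mu^2n).
\]
We have $V=V^N\oplus V_X$, where $V_X=(V^N)^\perp$ consists of the words of even weight on every $N$-orbit. Write $y=y_N+y_X$ accordingly. The component $y_N$ records the parities of $y$ on the $N$-orbits.

Our parity checks will take values in a module $Q=\bigoplus_{e\subseteq X}F_e^{q_e}$. Put
\[
\varrho(T)=\dim_{\F_2}Q_T,\qquad\theta=p^{-2},\qquad\sigma=\frac{C_1|B|}{2^b\,|Q|\,|G|}.
\]

\begin{lemma}\label{lem:Q}
The integers $q_e$ can be chosen so that $2^{-p^a-2}<\sigma\le1/4$ and, for every closed $T\subseteq X$,
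\begin{equation}\label{eq:redundancy}
\varrho(T)=t\Bigl(h(\delta)|T|+\theta\bigl(|T\cap X_0|-\mu|T|\bigr)+O(\mu^2|T|)\Bigr).
\end{equation}
In particular, $|Q|=2^{nh(\delta)+o(n)}$, and $\varrho(T)\le(1-c_0)t|T|$ for a constant $c_0>0$.
\end{lemma}
\begin{proof}
For $e\subseteq X_0$, take $q_e=\lfloor(h(\delta)+\theta-\theta\mu)t\rfloor$. Start the other $q_e$ at zero, and increase them one at a time, in cyclic order, until $\sigma\le1/4$. Each step multiplies $|Q|$ by at most $2^{p^a}$, which gives the lower bound on $\sigma$. It follows that
\[
\log|Q|=nh(\delta)-b+O(p^a)=\bigl(h(\delta)+O(\mu^2)\bigr)t|G|.
\]
The $q_e$ with $e\not\subseteq X_0$ differ from one another by at most one. They therefore satisfy
\[
\mu\bigl(h(\delta)+\theta\bigr)+(1-\mu)q_e/t=h(\delta)+O(\mu^2),
\]
that is, $q_e/t=h(\delta)-\theta\mu+O(\mu^2)$. This proves \eqref{eq:redundancy}.
\end{proof}

Choose an $R$-linear map $\Phi:V\to Q$ uniformly at random, and define
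\[
\cC=V_X\cap\ker\Phi.
\]
The map $\Phi$ vanishes on $V^N$. Its components $\Phi_e:V_e\to Q_e$ are independent uniform $F_e$-linear maps. If $y_X$ has spectrum $T$, then
\begin{equation}\label{eq:prob}
\Prob(\Phi y=0)=2^{-\varrho(T)}.
\end{equation}

We next describe the cosets. Let $L\le V^G$ be the $m$-dimensional space spanned by the indicator words of the short orbits. Let $j$ be the largest integer with $2^j\sigma\le m/50$. Then $j\ge0$ and $f+j=O(p^a)=o(t)$. By Varshamov's bound, there is a linear code of length $t$, dimension $f+j$ and relative distance at least $1/2-\delta_0/2$. Repeat its $t$ coordinates along the $t$ regular orbits, and write the first $f$ message bits on the fixed points. This gives a subspace $U\le V^G$ of dimension $f+j$ that vanishes on the short orbits and projects onto the fixed coordinates. It satisfies
\begin{equation}\label{eq:U}
\log|U|=O(p^a),\qquad\wt(u^\reg)\ge d\quad(0\ne u\in U).
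\end{equation}

If $u\in U$ has $i$ ones on the fixed points, put $\sigma_u=\sigma\Vol(n-f,d-1-i)/|B|$. Then
\begin{equation}\label{eq:sigma}
\sigma_u\le\frac14,\qquad\sum_{u\in U}\sigma_u=2^j\sigma\le\frac m{50}.
\end{equation}
Applying Lemma~\ref{lem:ball}(1) to the $n-f$ other coordinates, we obtain
\begin{equation}\label{eq:mean}
\frac{\#\{y\in B:y_N=u+z\}}{|Q|}\le|G|\sigma_u\qquad(u\in U,\ z\in L).
\end{equation}

\begin{proposition}\label{prop:criterion}
Suppose that $\cC$ has minimum distance at least $d$. Suppose also that there are words $z_u\in L$, for $u\in U$, such that $u+v+z_u+z_v+\cC$ is disjoint from $B$ whenever $u\ne v$. Then
\[
A(n,d)\ge\frac{|G|m}{100\,C_1}\cdot\frac{2^n}{|B|}.
\]
\end{proposition}
\begin{proof}
The cosets $u+z_u+\cC$ are distinct, and their union has minimum distance at least $d$. Since $\dim V_X=n-b-f$, its size is at least
\[
\frac{2^{f+j}\,2^{n-b-f}}{|Q|}=\frac{2^j\sigma|G|}{C_1}\cdot\frac{2^n}{|B|}.
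\]
The choice of $j$ gives $2^j\sigma>m/100$.
\end{proof}

\section{Words vanishing in some factors}\label{sec:vanishing}

Call a closed set $T\subseteq X$ \emph{thin} if $|T|\le(1-1/p)|G|$, and \emph{thick} otherwise. The first estimate is the place where we use the stability theorem and the subgroup structure of $G$.

\begin{proposition}\label{prop:thin}
If $T$ is thin, then for every $x\in V$,
\[
\#\{y\in x+V_T:\wt(y^\reg)<d\}\le2^{\varrho(T)-\mu^2t|T|}.
\]
\end{proposition}
\begin{proof}
We may assume $T\ne\varnothing$. Apply Theorem~\ref{thm:stability} with the relative weight $d/n_1=\delta+O(\mu^3)$, and let $K$ and $s$ be as in that theorem. By \eqref{eq:dimVT}, the logarithm of the count is at most
\[
t\bigl(h(\delta)|T|-s+O(\mu^2|T|)\bigr).
\]
In view of \eqref{eq:redundancy} and $\theta/\mu\to\infty$, it suffices to show that
\begin{equation}\label{eq:slack}
s+\theta\bigl(|T\cap X_0|-\mu|T|\bigr)\ge\theta\mu|T|.
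\end{equation}

Put $D=|T\mathbin{\triangle}K^\perp|$. If $D\ge|T|/p$, then $s\ge c|T|/(kp)\ge2\theta|T|$, and \eqref{eq:slack} holds. This covers $K=1$, because $T$ is thin.

Otherwise $K\ne1$ and $s\ge cD/k\ge2\theta D$. As $|K\cap Z|\ge p$, we have
\[
|K^\perp\cap Z^\perp|=\frac{|G|}{|KZ|}\ge p\mu|K^\perp|.
\]
Since $T\cap X_0=T\cap Z^\perp$, it follows that
\[
|T\cap X_0|\ge p\mu(|T|-D)-D\ge p\mu|T|-2D.
\]
The left-hand side of \eqref{eq:slack} is thus at least $\theta(p-1)\mu|T|$.
\end{proof}

Call a word \emph{ordinary} if it has more ones than zeros on at most $m/\sqrt p$ short orbits. Let $B^\circ$ be the set of ordinary words in $B$. It is $G$-invariant. If $y+z$ and $y+z'$ are ordinary, with $z,z'\in L$, then $z$ and $z'$ differ on at most $2m/\sqrt p$ short orbits. Hence, uniformly in $y\in V$,
\begin{equation}\label{eq:lifts}
\#\{z\in L:y+z\in B^\circ\}\le2^{o(m)}.
\end{equation}

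\begin{proposition}\label{prop:thick}
If $T$ is thick, then for every $x\in V$,
\[
|B\cap(x+V_T)|\le n^2\,2^{\varrho(T)-c_0t|X\setminus T|},
\qquad
|(B\setminus B^\circ)\cap(x+V_T)|\le2^{\varrho(T)-cm\ell/\sqrt p}.
\]
\end{proposition}
\begin{proof}
We use \eqref{eq:tilt}. Under $\Prob_\delta$, the restrictions of a word to different orbits are independent. On each regular orbit, membership in $x+V_T$ prescribes the component in $R_{\widehat G\setminus T}$, and
\[
|\widehat G\setminus T|=\mu^2|G|+|X\setminus T|<|G|/p.
\]
Since $p\ge\ln^2n$, we have $(1+(1-2\delta)^p)^n\le2$. By Lemma~\ref{lem:balanced}(2), the conditions on the regular orbits hold with probability at most $2\cdot2^{-\mu^2n_1-t|X\setminus T|}$. On the short orbits, $m\ell/p$ parities of disjoint sets of size $p$ are prescribed. They hold with probability at most $2\cdot2^{-m\ell/p}$. Consequently,
\[
|B\cap(x+V_T)|\le4\cdot2^{nh(\delta)-b-t|X\setminus T|}.
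\]
The inequality $\sigma\le1/4$ gives $4\cdot2^{nh(\delta)-b}\le n^2|Q|$. Also $\log|Q|\le\varrho(T)+(1-c_0)t|X\setminus T|$. This proves the first bound.

For the second, replace the condition on the short orbits by the condition that the word is not ordinary. By Hoeffding's inequality, its probability is at most $2^m\exp(-2\delta_0^2m\ell/\sqrt p)$. The remaining factor $n^22^{m+m\ell/p}$ is $2^{o(m\ell/\sqrt p)}$.
\end{proof}

\begin{corollary}\label{cor:first}
With probability at least $3/4-o(1)$, both of the following hold:
\begin{enumerate}
\item $\cC$ has minimum distance at least $d$;
\item for $0\ne u\in U$, every word of $B\cap(u+L+\cC)$ is ordinary and has trivial stabilizer in $G$.
\end{enumerate}
\end{corollary}
\begin{proof}
Consider the pairs $(u,y)$ in which $u\in U$, $y$ is a nonzero word of $\cC$ with thin spectrum, and $\wt((u+y)^\reg)<d$. By \eqref{eq:prob} and Proposition~\ref{prop:thin}, their expected number is at most
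\[
|U|\bigl((1+2^{-\mu^2t})^{|G|}-1\bigr)=o(1),
\]
because $\mu^2t\ge p^{a+k}$. Suppose there is no such pair. By \eqref{eq:U}, for every word $y$ in (2), and every nonzero $y\in B\cap\cC$, the component $y_X$ has thick spectrum. A word fixed by $g\ne1$ has its spectrum in $\langle g\rangle^\perp$, which has at most $|G|/p$ elements. All these words therefore have trivial stabilizer.

By Proposition~\ref{prop:thick}, the expected number of words $y$ in $(B\setminus B^\circ)\cap(U+L+\cC)$ for which $y_X$ has thick spectrum is at most
\[
|U|\,2^{m+|G|-cm\ell/\sqrt p}=o(1).
\]
This gives (2).

By the same proposition, the expected number of words of $B\cap\cC$ with a thick spectrum different from $X$ is at most $n^2((1+2^{-c_0t})^{|G|}-1)=o(1)$. By \eqref{eq:mean}, the expected number with spectrum $X$ is at most $|G|/4$. These last words form orbits of size $|G|$, so the probability that one exists is at most $1/4$.
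\end{proof}

\section{Selecting the invariant cosets}\label{sec:cosets}

For $u\in U$ and $z\in L$, put
\[
B_{u,z}=\{y\in B^\circ:y_N=u+z\},\qquad
\cN_u(z)=|B_{u,z}\cap\ker\Phi|,\qquad
\Delta_u(z)=\cN_u(z)-\frac{|B_{u,z}|}{|Q|}.
\]
For a character $\xi:L\to\{\pm1\}$, write $\widehat\Delta_u(\xi)=\sum_{z\in L}\xi(z)\Delta_u(z)$. The greedy selection needs these coefficients to be exponentially smaller than $2^m$.

\subsection{A uniform bound for the Fourier coefficients}

For closed $S\subseteq X$, define
\[
P_S(y)=\prod_{e\subseteq S}\bigl(\one[\Phi_ey_e=0]-|Q_e|^{-1}\bigr)\prod_{e\subseteq X\setminus S}|Q_e|^{-1}.
\]
Then $\one[\Phi y=0]=\sum_SP_S(y)$ and $P_\varnothing=|Q|^{-1}$. Hence
\[
\Delta_u=\sum_{S\ne\varnothing}\Delta_{u,S},\qquad\text{where}\quad\Delta_{u,S}(z)=\sum_{y\in B_{u,z}}P_S(y).
\]
Small sets $S$ are treated through the dual code. Large sets are treated by a fourth moment, as in the theory of quasirandom graphs \cite{CGW}.

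\begin{lemma}\label{lem:smallS}
With probability $1-o(1)$, we have $|\Delta_{u,S}(z)|\le2^{-cn}$ for all $u\in U$, all $z\in L$, and all closed $S\subseteq X$ with $0<|S|<|G|/p$.
\end{lemma}
\begin{proof}
For an $\F_2$-linear functional $\lambda$ on $Q$, define $w_\lambda\in V_X$ by $\langle w_\lambda,y\rangle=\lambda(\Phi y)$. Say that $\lambda$ has type $S$ if it is nonzero on $Q_e$ exactly for $e\subseteq S$. There are at most $2^{\varrho(S)}$ such functionals, and
\begin{equation}\label{eq:dual}
P_S(y)=|Q|^{-1}\sum_{\lambda\text{ of type }S}(-1)^{\langle w_\lambda,y\rangle}.
\end{equation}

If $\lambda$ has type $S$, then $\lambda\circ\Phi$ is a uniform functional on $V_S$, and vanishes on the other components. Thus $w_\lambda^\reg$ is uniform in $R_{S^{-1}}^t$. Choose $0<\delta_1<1/2$ with $h(\delta_1)=c_0/2$. By Lemma~\ref{lem:balanced}(1), $w_\lambda^\reg$ has weight at most $\delta_1n_1$ with probability at most $2^{-(1-c_0/2)t|S|}$. The sum of these probabilities over all $\lambda\ne0$ is at most $(1+2^{-c_0t/2})^{|G|}-1=o(1)$. We may therefore assume that $\wt(w_\lambda^\reg)>\delta_1n_1$ for all $\lambda\ne0$.

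Let $w=w_\lambda$ with $\lambda\ne0$. Since $0\ne w\in V_X$, some $g\in N$ has $gw\ne w$, and $w+gw=w_{\lambda'}$ for some $\lambda'\ne0$. For $v\in V^N$ we have $w+gw=(w+v)+g(w+v)$. Thus $(w+v)^\reg$ has weight at least $\delta_1n_1/2$. Adding the all-one word to $v$ shows that its weight is also at most $n_1-\delta_1n_1/2$.

Expanding the condition $y_N=u+z$ in characters gives
\[
\Bigl|\sum_{y\in B_{u,z}}(-1)^{\langle w,y\rangle}\Bigr|\le\max_{v\in V^N}\Bigl|\sum_{y\in B^\circ}(-1)^{\langle w+v,y\rangle}\Bigr|.
\]
Fix the coordinates of $y$ outside the regular orbits, in one of $2^{o(n)}$ ways. The condition $y\in B^\circ$ then either fails or says that $y^\reg$ lies in a Hamming ball of radius less than $d$ about zero. Lemma~\ref{lem:ball}(2), in length $n_1$, bounds the right-hand side by $2^{nh(\delta)-cn+o(n)}$. Substitute this in \eqref{eq:dual}, and use $\varrho(S)\le n/p$ and $|Q|=2^{nh(\delta)+o(n)}$.
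\end{proof}

\begin{lemma}\label{lem:largeS}
Let $S\subseteq X$ be closed with $|S|\ge|G|/p$. Then, uniformly in $u$, $\xi$ and $S$,
\[
\E\,\widehat\Delta_{u,S}(\xi)^4\le2^{2m+o(m)}.
\]
\end{lemma}
\begin{proof}
Put $B_u=\bigcup_{z\in L}B_{u,z}$. The fourth moment is at most the sum of $|\E\prod_iP_S(y_i)|$ over all $\mathbf y=(y_1,\ldots,y_4)\in B_u^4$. Each expectation is a product over the blocks. If, for some $e\subseteq S$, one of the vectors $(y_i)_e$ is outside the $F_e$-span of the other three, then the factor of $e$ is zero. Call $\mathbf y$ \emph{linked} if this happens for no $e\subseteq S$.

Let $\Pi(\mathbf y)$ be the probability that all four words lie in $\ker\Phi$. The factor of a block $e$ expands into at most $16$ terms. If the four vectors $(y_i)_e$ have rank $r$, each term has modulus at most $|Q_e|^{-r}$. Hence $|\E\prod_iP_S(y_i)|\le16^{|G|}\Pi(\mathbf y)$. Since $|G|=o(m)$, it suffices to bound the sum of $\Pi(\mathbf y)$ over the linked quadruples.

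Fix an ordering of the four words. Let $T_i$ be the union of the blocks $e\subseteq X$ in which the $i$-th word is outside the span of the earlier ones. Then
\[
\Pi(\mathbf y)=\prod_{i=1}^42^{-\varrho(T_i)}.
\]
Given the earlier words, there are at most $2^{|G|}$ choices for $T_i$. The $X$-component of the $i$-th word then lies in one of at most $2^{3|G|}$ cosets of $V_{T_i}$. We sum $2^{-\varrho(T_i)}$ over the choices of the $i$-th word in $B_u$, and obtain at most
\[
\begin{array}{ll}
2^{m+o(m)}&\text{from thick }T_i,\\
2^{o(m)}&\text{from thin }T_i,\\
2^{-m}&\text{from thin }T_i\text{ with }|T_i|\ge|G|/p.
\end{array}
\]
The first line follows from Proposition~\ref{prop:thick}, summed over $z\in L$. The other two follow from Proposition~\ref{prop:thin} and \eqref{eq:lifts}, because $m=o(\mu^2n_1/p)$.

Consequently, the quadruples for which some ordering has two thin sets, or a thin set of size at least $|G|/p$, contribute at most $2^{2m+o(m)}$. For a linked quadruple, $T_4$ is disjoint from $S$, and so is thin in every ordering. Thus, for the remaining quadruples, in every ordering the sets $T_1,T_2,T_3$ are thick and $|T_4|<|G|/p$.

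For such a quadruple, let $E$ be the union of $X\setminus T_1$, $X\setminus T_2$, $X\setminus T_3$ and $T_4$ over all $24$ orderings. Then $|E|\le96|G|/p$. In a block of $X\setminus E$, any three of the four vectors are independent and all four are dependent. They therefore satisfy a relation with four nonzero coefficients. Taking these coefficients in such blocks, and $1$ in all other blocks, we obtain units $\alpha_1,\ldots,\alpha_4$ of $R$ with
\[
\alpha_1y_1+\alpha_2y_2+\alpha_3y_3+\alpha_4y_4\in V^N\oplus V_E.
\]
The space on the right has dimension $o(n)$ by \eqref{eq:dimVT}. There are at most $2^{5|G|}$ choices for $E$ and the units. By Lemma~\ref{lem:ball}(3), the number of remaining quadruples is at most $2^{(3h(\delta)-c)n+o(n)}$. For each of them, the thickness of $T_1,T_2,T_3$ gives
\[
\Pi(\mathbf y)\le|Q|^{-3}\,2^{3n/p}=2^{-3nh(\delta)+o(n)}.
\]
Their total contribution is less than one.
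\end{proof}

\begin{corollary}\label{cor:fourier}
With probability $1-o(1)$, we have $|\widehat\Delta_u(\xi)|\le2^{7m/8}$ for all $u\in U$ and all characters $\xi$ of $L$.
\end{corollary}
\begin{proof}
There are at most $2^{|G|}=2^{o(m)}$ sets $S$. On the event of Lemma~\ref{lem:smallS}, those with $0<|S|<|G|/p$ contribute less than one in total. By Lemma~\ref{lem:largeS} and Markov's inequality, the probability that $|\widehat\Delta_{u,S}(\xi)|>2^{13m/16}$ for a given triple $(u,\xi,S)$ with $|S|\ge|G|/p$ is at most $2^{-5m/4+o(m)}$. The number of triples is at most $2^{m+o(m)}$, so the union bound applies.
\end{proof}

\subsection{Existence in every sufficiently large length}

The last step is a partite form of the greedy argument of Alon, Krivelevich and Sudakov \cite{AKS} for independent sets in pseudorandom graphs.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $\Phi$ satisfying the conclusions of Corollaries~\ref{cor:first} and~\ref{cor:fourier}. For $u\ne0$, the coset $u+z+\cC$ is $G$-invariant. If it meets $B$, then Corollary~\ref{cor:first}(2) gives $\cN_u(z)\ge|G|$. On the other hand, \eqref{eq:mean} gives
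\begin{equation}\label{eq:upper}
\cN_u(z)\le|G|\sigma_u+\Delta_u(z).
\end{equation}

We choose the words $z_v$, for $v\in U$, one at a time. For each $v$ not yet treated we keep a set $L_v\subseteq L$ of candidates, initially equal to $L$. We show by induction that these sets always have at least $2^{19m/20}$ elements.

Suppose that $v$ is next. For every other untreated $w\in U$, put
\[
\Lambda_w(z)=\sum_{z'\in L_w}\Delta_{v+w}(z+z').
\]
Parseval's identity and Corollary~\ref{cor:fourier} give $\sum_{z\in L}\Lambda_w(z)^2\le2^{7m/4}|L_w|\le2^{11m/4}$. Averaging over $L_v$, we find $z_v\in L_v$ with $\sum_w\Lambda_w(z_v)^2\le|U|2^{9m/5}$. Since $|U|=2^{o(m)}$, every such $w$ satisfies
\[
|\Lambda_w(z_v)|\le|U|^{1/2}\,2^{9m/10}\le\frac{|L_w|}{4|U|}.
\]
Remove from $L_w$ the words $z'$ for which $v+w+z_v+z'+\cC$ meets $B$. By \eqref{eq:upper}, their number is at most
\[
\frac1{|G|}\sum_{z'\in L_w}\cN_{v+w}(z_v+z')\le\Bigl(\sigma_{v+w}+\frac1{4|U|}\Bigr)|L_w|.
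\]
The factor in parentheses is at most $1/2$, and $1-x\ge4^{-x}$ for $0\le x\le1/2$. For fixed $w$, the elements $v+w$ are distinct at different steps. By \eqref{eq:sigma}, all the removals so far leave at least
\[
2^m\,4^{-m/50-1/4}\ge2^{19m/20}
\]
words in $L_w$. This completes the induction.

The chosen words satisfy the hypothesis of Proposition~\ref{prop:criterion}. Together with \eqref{eq:sizes}, this yields
\[
A(n,d)\ge\frac{n^2p^{-9k-6}}{100\,C_1}\cdot\frac{2^n}{\Vol(n,d-1)}.
\]
Finally, $k\ln p\le\sqrt{\ln n\,\ln p}$ and $\ln p=(2+o(1))\ln\ln n$. Hence
\[
(9k+6)\ln p+\ln(100\,C_1)\le\bigl(9\sqrt2+o(1)\bigr)\sqrt{\ln n\,\ln\ln n},
\]
and $9\sqrt2<13$.
\end{proof}

\begin{remark}
The gain in Proposition~\ref{prop:criterion} is a constant multiple of $|G|m$, and both factors are at most $n$. The exponent $2$ is therefore the limit of this construction. We do not know whether a larger exponent holds for $A(n,d)$.
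\end{remark}

\end{document}
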